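\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Arnold's conjecture on local intersection multiplicities]{Which plane germs satisfy Arnold's conjecture\\ on local intersection multiplicities?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Arnold conjectured that, for a finite holomorphic germ $f:(\C^2,0)\to(\C^2,0)$ and two curve germs $C$ and $D$, the intersection multiplicities $D\cdot f^n(C)$ grow at most exponentially if they are all finite. Gignac found a counterexample. We determine the germs for which the conjecture is true: they are exactly those having no iterate which acts as a full shift on a Cantor set of curves. For every other germ the multiplicities can grow arbitrarily fast. We also prove that the conjecture is generically true in two senses. For every $f$, the curves $D$ for which it fails with some $C$ pass through only countably many infinitely near points, and so form a set of infinite codimension. For $f$ with a very general leading homogeneous part, it holds for all $C$ and $D$.
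\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Intersection numbers produced by iterating a polynomial map grow at most exponentially, by B\'ezout's theorem. Arnold proposed a series of problems asking how much of this survives when no degree is available. The present paper is about the local holomorphic one.

Let $f:(\C^2,0)\to(\C^2,0)$ be a finite holomorphic germ. A {\em branch} is an irreducible formal curve through the origin. We call a pair of branches $(C,D)$ {\em admissible} if $f^n(C)\ne D$ for every $n\ge0$, so that all the numbers
$$\mu(n):=D\cdot f^n(C)$$
are finite. Let us say that $f$ has the {\em Arnold property} if $\mu(n)$ grows at most exponentially for every admissible pair of convergent branches. The same bound then holds for reducible curves, by additivity.

Arnold conjectured that every $f$ has this property (\cite[\S5]{A1}, \cite[Problem 1994-49]{A2}). He proved it for invertible germs, and for some germs with exactly one zero eigenvalue. Gignac \cite{G} showed that it fails for $(x^2-y^4,y^4)$. He also proved the exponential bound, for any $f$, when both curves are very general members of a linear system. This leaves open which germs and which curves obey the conjecture, and in particular whether a generic superattracting germ has the Arnold property.

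We answer these questions. There is only one mechanism of failure, namely a {\em Cantor bouquet}: a family of convergent branches on which an iterate of $f$ acts as the full shift (Theorem \ref{main1}). For any $f$, a condition of infinite codimension on $D$ alone accounts for all failures, however $C$ is chosen (Theorem \ref{main2}). When the leading homogeneous part of $f$ is nondegenerate and its tangent map has no exceptional point, the criterion becomes an explicit condition on the critical curve, which is vacuous for a very general leading part (Theorem \ref{main3}). Table \ref{samples} gives some samples.

\begin{table}[h]
$$\begin{array}{l|c}
\hline
\mbox{germ} & \mbox{Arnold property}\\
\hline
Df(0)\ \mbox{not nilpotent} & \mbox{yes}\\
(y^2,\;y^2-2x^2)+\mbox{any terms of order}\ge3 & \mbox{yes}\\
(x^3+y^3,\;xy^2) & \mbox{yes}\\
(x^3+y^3,\;xy^2+x^4)+\mbox{any terms of order}\ge5 & \mbox{no}\\
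\hline
\end{array}$$
\caption{Samples of finite germs}\label{samples}
\end{table}

The theorems are stated precisely in \S\ref{thms}. The main task is to produce a bouquet from a single orbit $f^n(C)$ that approaches $D$ too fast. It is done in four steps.

\begin{itemize}
\item[(i)] We work in the valuative tree of Favre--Jonsson. A theorem of Gignac--Ruggiero implies that, with at most two exceptions for $D$, a small ball around $D$ pulls back along the orbit to arbitrarily small balls.
\item[(ii)] Two different returns give a horseshoe in the tree. Its points are valuations, and a priori they need not be curves.
\item[(iii)] By comparing value groups, we show that the orders of the returning arcs involve only finitely many primes. The two returns can therefore be chosen with {\em integral} attraction rates.
\item[(iv)] Integrality allows us to shadow a part of the horseshoe by convergent arcs of a fixed order.
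\end{itemize}

All results are in dimension two; for higher dimensions see \S\ref{persp}. Throughout, $R=\C[[x,y]]$, $\mm$ is its maximal ideal, and $m(C)$ is the multiplicity of $C$. We put $e=\dim_\C R/(f_1,f_2)$ for $f=(f_1,f_2)$, and we fix $a\ge1$ with $\mm^a\subset(f_1,f_2)$. The Jacobian determinant of a germ $g$ is $J_g$, and $\sigma$ denotes the shift on sequences.

Section 2 collects known material, and \S3 contains the statements and examples. Step (iv) is treated in \S4, and the proofs are completed in \S5.

\section{Preliminaries}

\subsection{Background}

\subsubsection{\bf Invertible germs}
If $f$ is invertible, then $\mu(n)$ is bounded for every admissible pair of convergent branches \cite{A1}. Seigal--Yakovenko \cite{SY} gave another proof. We use this result as it stands.

\subsubsection{\bf Superattracting germs}
The germ $f$ is {\em superattracting} if $Df(0)$ is nilpotent. Cantor bouquets of stable curves were constructed by Yamagishi \cite{Y} at indeterminacy points of rational maps. Gignac \cite{G} constructed one for his germ and observed that it forces arbitrarily fast growth; Lemma \ref{fast} below is his argument.

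Dujardin--Favre--Ruggiero \cite{DFR} studied germs formally conjugate to skew products $(z^d,P(z,w))$ with $2\le\deg_wP<d$. They exhibit an invariant compact set of valuations, and they show that it consists of curves when it contains no critical branch. Germs of this kind appear after one blow-up in the setting of Theorem \ref{main3}, and their result is the closest predecessor of Proposition \ref{shadow}.

\subsection{A digest of the valuative tree}
The facts in this subsection are in \cite[Chap.~3--5]{FJ1}.

Let $\V$ be the set of semivaluations $\nu:R\to[0,\infty]$ which are trivial on $\C^*$ and satisfy $\min_{\mm}\nu=1$. We call them valuations for short. The set $\V$ is compact for pointwise convergence. For the pointwise order it is a complete tree whose root is the order of vanishing $\nu_\mm$. We write $\wedge$ for the infimum.

The {\em skewness} $\alpha(\nu)=\sup_{0\ne\psi\in\mm}\nu(\psi)/\nu_\mm(\psi)$ maps $[\nu_\mm,\nu]$ homeomorphically onto $[1,\alpha(\nu)]$. A branch $\Gamma$ defines a maximal element of infinite skewness,
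$$\psi\longmapsto \Gamma\cdot\{\psi=0\}/m(\Gamma),$$
which we also denote by $\Gamma$. Convergent branches are dense in $\V$. The point of $[\nu_\mm,\Gamma]$ with skewness $t$ is written $\nu_{\Gamma,t}$. The points $\nu_{\Gamma,t}$ with $t<\infty$ are called {\em quasimonomial}, and they are exactly the non-maximal elements of $\V$.

If $\psi$ is an irreducible equation of $\Gamma$, then
\begin{equation}\label{contact}
\la\nu,\Gamma\ra:=\alpha(\nu\wedge\Gamma)=\nu(\psi)/m(\Gamma).
\end{equation}
This {\em contact} is continuous in $\nu$, and it is infinite only at $\nu=\Gamma$. For two branches it equals $C\cdot D/(m(C)m(D))$. Suppose that neither is tangent to $x=0$. Let $\varphi_1,\dots,\varphi_{m(C)}$ be the Puiseux roots of $C$, and let $\varphi$ be any Puiseux root of $D$. Then
\begin{equation}\label{puiseux}
\la C,D\ra=\frac1{m(C)}\sum_j\ord_x(\varphi_j-\varphi).
\end{equation}
It follows from \eqref{contact} that
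\begin{equation}\label{izumi}
\nu'\le\nu,\ \ \alpha(\nu)<\infty\quad\Longrightarrow\quad \nu\le\frac{\alpha(\nu)}{\alpha(\nu')}\,\nu'.
\end{equation}

A {\em ball} is an open set of the form
$$B(\Gamma,s)=\{\nu\in\V : \la\nu,\Gamma\ra>s\},\qquad 1\le s<\infty.$$
Its closure is obtained by adding the {\em base point} $\nu_{\Gamma,s}$. Any branch in a ball may serve as its center, and all these branches have the same tangent. If a ball contains $\nu$, it contains every $\nu'\ge\nu$.

\subsection{A digest of valuative dynamics}
Following \cite{FJ2}, put
$$f_*\nu(\psi)=\nu(\psi\circ f),\qquad c(f,\nu)=\min_i\nu(f_i),\qquad f_\bullet\nu=f_*\nu/c(f,\nu).$$
The {\em attraction rate} $c(f,\nu)$ is continuous in $\nu$, lies in $[1,a]$, and is multiplicative along orbits. The map $f_\bullet:\V\to\V$ is continuous. If $f$ is superattracting, then $c(f^n,\nu)\ge2$ for $n\ge2$.

For a branch $C$ parametrized by an arc $\gamma(t)$, we have $f_\bullet C=f(C)$ and $c(f,C)=\ord(f\circ\gamma)/\ord\gamma$. In particular $m(f^n(C))\le a^nm(C)$. Hence $\mu(n)$ grows at most exponentially if and only if $\la f^n(C),D\ra$ does.

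\begin{thm}[{\cite[Thm.~3.1]{GR1}, see also \cite{GR2}}]\label{GR}
If $f$ is superattracting, there is a subset $S\subset\V$, either a point or a closed segment, with the following properties. Every point of $S$ is fixed by $f^2_\bullet$. For every quasimonomial $\nu$, any neighborhood of $S$ contains $f_\bullet^n\nu$ for all large $n$.
\end{thm}

We put $r(\Gamma):=\max_{\nu\in S}\la\nu,\Gamma\ra$. It is finite unless $\Gamma\in S$.

\begin{lem}\label{basic}
\begin{enumerate}
\item If $\nu'\le\nu\le\lambda\nu'$, then $f_\bullet^n\nu\le\lambda f_\bullet^n\nu'$ for all $n$.
\item If $\alpha(\nu)>a$ and $\nu'\ge\nu$, then $c(f,\nu')=c(f,\nu)$, and hence $f_\bullet\nu'\ge f_\bullet\nu$.
\item If $f$ is superattracting and $\alpha(\nu)<\infty$, then $\limsup_n\la f_\bullet^n\nu,\Gamma\ra\le r(\Gamma)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We have $f^n_*\nu\le\lambda f^n_*\nu'$ and $c(f^n,\nu)\ge c(f^n,\nu')$.

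(2) Take $i$ with $\nu(f_i)=c(f,\nu)\le a$. Every branch $\Gamma$ of $f_i$ satisfies $\la\nu,\Gamma\ra\le a<\alpha(\nu)$, so $\nu'\wedge\Gamma=\nu\wedge\Gamma$. Thus $\nu'(f_i)=\nu(f_i)$, which gives $c(f,\nu')\le c(f,\nu)$. The opposite inequality is clear.

(3) Given $\lambda>1$, choose a quasimonomial $\nu'\le\nu$ with $\alpha(\nu)\le\lambda\alpha(\nu')$. By \eqref{izumi}, (1) and Theorem \ref{GR}, the upper limit is at most $\lambda r(\Gamma)$.
\end{proof}

We also record two elementary local computations.

\begin{lem}\label{local}
Let $g$ be a finite germ and $D$ a branch with $g(D)=D$. There are constants $\kappa>0$ and $l\ge0$ such that $\la g_\bullet\nu,D\ra=\kappa\la\nu,D\ra+l$ on some ball centered at $D$.
\end{lem}

\begin{proof}
Let $\phi$ be an irreducible equation of $D$, and write $\phi\circ g=\phi^k\psi$ with $k\ge1$ and $\phi\nmid\psi$. Both $\nu(\psi)$ and $c(g,\nu)$ are constant on a small ball around $D$, by \eqref{contact} and Lemma \ref{basic}(2).
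\end{proof}

\begin{lem}\label{rankone}
Let $g$ be a holomorphic germ with eigenvalues $\lambda\ne0$ and $0$. In suitable formal coordinates,
$$g=(x(\lambda+A),\,yA'),\qquad A,A'\in\mm.$$
For an arc $(x(t),y(t))$ with both components nonzero, $g$ preserves $\ord x(t)$ and strictly increases $\ord y(t)$. In particular, no branch other than the two axes is mapped onto itself.
\end{lem}

\begin{proof}
Write $g=(\lambda x+P,Q)$ with $P,Q\in\mm^2$. Consider the equations
$$u(\lambda x+P(x,u))=Q(x,u),\qquad \lambda v+P(v,y)=v(Q(v,y))$$
for series $u(x)$ and $v(y)$ of order at least $2$. They express $\lambda^nu_n$ and $\lambda v_n$ through earlier coefficients, so they have solutions. The curves $y=u(x)$ and $x=v(y)$ are invariant, and we take them as the axes. The rest is immediate.
\end{proof}

\section{Cantor bouquets and the Arnold property}

\subsection{Cantor bouquets}

\begin{definition}
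A {\em Cantor bouquet} for $f$ is a family of pairwise distinct convergent branches $C_\omega$, $\omega\in\{0,1\}^\N$, with two properties.
\begin{enumerate}
\item There is $q\ge1$ such that $f^q(C_\omega)=C_{\sigma\omega}$ for all $\omega$.
\item The contact $\la C_\omega,C_{\omega'}\ra$ tends to $\infty$, uniformly, with the length of the common prefix of $\omega$ and $\omega'$.
\end{enumerate}
\end{definition}

\begin{lem}[cf.~\cite{G}]\label{fast}
Suppose that $f$ has a Cantor bouquet. For any real sequence $(b_n)$ there is an admissible pair of convergent branches with $\mu(n)>b_n$ for infinitely many $n$.
\end{lem}

\begin{proof}
Take $D=C_{000\cdots}$ and $C=C_\omega$ with $\omega=1\,0^{k_1}1\,0^{k_2}\cdots$ and all $k_i\ge1$. The position $j_i$ where the $i$-th block of zeros begins depends only on $k_1,\dots,k_{i-1}$. By (2) we can choose $k_i$ so large that $\mu(qj_i)>b_{qj_i}$. If $f^n(C)=D$ for some $n$, then $C_{\sigma^j\omega}$ is fixed by $f^q$ for large $j$. This is impossible, since $\omega$ is not eventually constant.
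\end{proof}

\subsection{Main Theorems}\label{thms}

\begin{thm}\label{main1}
{\bf (Dichotomy)} A finite germ $f:(\C^2,0)\to(\C^2,0)$ has the Arnold property if and only if it has no Cantor bouquet. If it does not have the property, then it is superattracting, and $\mu(n)$ can exceed any prescribed sequence infinitely often.
\end{thm}

Call a convergent branch $D$ {\em wild} if there is a convergent branch $C$ such that $(C,D)$ is admissible and $\mu(n)$ has no exponential bound.

\begin{thm}\label{main2}
{\bf (Generic curves)} For every finite germ $f$, only countably many infinitely near points of the origin lie on wild branches.
\end{thm}

Thus the wild branches have only countably many tangents, and the smooth ones have only countably many jets of each order. Outside this set the conjecture holds for {\em every} $C$, even one chosen in terms of $D$.

We say that $f$ is {\em nondegenerate of order $c\ge2$} if $f=F+(\mbox{terms of order}>c)$, where $F$ is homogeneous of degree $c$ and $F^{-1}(0)=\{0\}$. Then $F$ induces a rational map $T$ of degree $c$ on the line $\bP^1$ of tangent directions. An {\em exceptional point} of $T$ is a totally ramified fixed point of $T^2$. A cycle of $T$ is {\em critical} if it contains a critical point.

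\begin{thm}\label{main3}
{\bf (Generic germs)} Let $f$ be nondegenerate, and assume that $T$ has no exceptional point. Then $f$ has the Arnold property if and only if the following holds for every point $p$ of a critical cycle of $T$, where $q$ is the period of $p$.
\begin{itemize}
\item[$(*)$] The curve $J_{f^q}=0$ has exactly one branch tangent to $p$, and this branch is smooth and invariant under $f^q$.
\end{itemize}
In particular, every nondegenerate germ whose tangent map has no critical cycle has the Arnold property.
\end{thm}

\subsection{Examples}

\subsubsection{\bf Very general leading part}
Let $\zeta^c=1$ and $\zeta\ne1$. The map $T(u)=1+(\zeta-1)u^{-c}$ has critical points $0$ and $\infty$, with orbit $0\mapsto\infty\mapsto1\mapsto\zeta\mapsto\zeta$. So it has no critical cycle. Having a critical cycle of a given period is an algebraic condition on $F$, and this example shows that the condition is proper. Hence, for $F$ outside a countable union of proper algebraic subsets, every germ with leading part $F$ has the Arnold property. The case $c=2$ of the example is the second row of Table \ref{samples}.

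\subsubsection{\bf Failure determined by a $4$-jet}
For $F=(x^3+y^3,xy^2)$ and $u=y/x$ we have $T(u)=u^2/(1+u^3)$. Its four critical points are simple, so there is no exceptional point. The map $F$ itself satisfies $(*)$, because the critical curves of its iterates are unions of lines.

Now add $(0,x^4)$ and any terms of order at least $5$. An arc $(t,O(t^2))$ is then sent to $(t^3+\cdots,t^4+\cdots)$. So no smooth branch tangent to the critical fixed direction $u=0$ is invariant, and the Arnold property fails.

\section{Shadowing by convergent branches}

\subsection{Lifting arcs}
The following lemma is a variant of Tougeron's implicit function theorem \cite{T}. The precision lost to the Jacobian is recovered from a reparametrization of order at least two. All arcs vanish at $t=0$.

\begin{lem}\label{lift}
Let $L\ge1$, and consider a finite directed graph with a convergent arc $\beta_v$ at each vertex $v$. Suppose that each edge $\epsilon:v\to v'$ carries a holomorphic germ $g_\epsilon$, a convergent arc $\gamma_\epsilon$ and a convergent series $\tau_\epsilon(t)$ of order at least $2$, such that
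$$\gamma_\epsilon\equiv\beta_v \bmod t^L,\qquad
g_\epsilon\circ\gamma_\epsilon\equiv\beta_{v'}\circ\tau_\epsilon \bmod t^{2L},\qquad
\ord J_{g_\epsilon}(\gamma_\epsilon)<L.$$
Then to each infinite path $\pi$, with first edge $\epsilon:v\to v'$, one can assign a convergent arc $\delta_\pi\equiv\beta_v \bmod t^L$ so that
$$g_\epsilon\circ\delta_\pi=\delta_{\sigma\pi}\circ\tau_\epsilon.$$
If $\pi$ and $\pi'$ have the same first $k\ge1$ edges, then $\delta_\pi\equiv\delta_{\pi'}\bmod t^{L+k}$.
\end{lem}

\begin{proof}
Choose $\rho$ such that $|t^{-L}(\gamma_\epsilon-\beta_v)|\le\rho-1$ near $t=0$ for every edge. For small $r>0$, let $\mathcal A_v$ be the set of arcs $\beta_v+t^Lh$, where $h$ is holomorphic and $|h|\le\rho$ on $|t|<r$.

Fix an edge $\epsilon:v\to v'$ and drop it from the notation. For small $r$, the map $\tau$ sends the disc $|t|<r$ into itself. For $\delta\in\mathcal A_{v'}$ we can therefore write
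$$\delta\circ\tau-g\circ\gamma=t^{2L}w,$$
where $w$ is bounded on this disc independently of $\delta$ and $r$. Taylor's formula gives
$$g(\gamma+t^Lh)=g(\gamma)+t^L\,Dg(\gamma)\,h+t^{2L}Q(t,h),$$
with $Q$ holomorphic and bounded for $t$ small and $|h|<2$. The matrix $A(t)=t^LDg(\gamma(t))^{-1}$ is holomorphic and vanishes at $0$. The equation $g(\gamma+t^Lh)=\delta\circ\tau$ becomes
\begin{equation}\label{fix}
h=A\,(w-Q(t,h)).
\end{equation}
For $r$ small enough, uniformly in the edge and in $\delta$, the right hand side is a contraction of the set of holomorphic $h$ with $|h|\le1$. Its fixed point defines $\Phi_\epsilon(\delta):=\gamma+t^Lh\in\mathcal A_v$.

Suppose that $\delta\equiv\delta'\bmod t^j$ with $j\ge L$. Then $w\equiv w'\bmod t^{2j-2L}$. Since $A(0)=0$, equation \eqref{fix} gives $h\equiv h'\bmod t^{2j-2L+1}$. Hence $\Phi_\epsilon(\delta)\equiv\Phi_\epsilon(\delta')\bmod t^{j+1}$.

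For a path $\pi$ with edges $\epsilon_i:v_i\to v_{i+1}$, the arcs $\Phi_{\epsilon_0}\cdots\Phi_{\epsilon_{k-1}}(\beta_{v_k})$ therefore converge $t$-adically as $k\to\infty$. The limit $\delta_\pi$ lies in $\mathcal A_{v_0}$ by Montel's theorem. The required equation and congruences pass to the limit.
\end{proof}

\subsection{From valuations to arcs}
Let $W_i=B(\Gamma_i,t_i)$ be finitely many disjoint balls contained in one ball. For each $i$, let $g_i$ be an iterate of $f$ whose attraction rate on $W_i$ is a constant {\em integer} $c_i\ge2$. Define $G$ on $\bigcup W_i$ by $G=g_{i\bullet}$ on $W_i$. The {\em itinerary} of $\nu$ is the sequence of indices of the balls containing $\nu,G\nu,G^2\nu,\dots$.

\begin{prop}\label{shadow}
Let $K\subset\bigcup W_i$ be compact with $G(K)\subset K$. Assume that all points of $K$ have infinite skewness and that none is a branch of any $J_{g_i}$. Then there is a finite directed graph, with vertices labelled by the indices $i$, having the following properties.
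\begin{enumerate}
\item The itinerary of any point of $K$ is the label sequence of an infinite path.
\item To each infinite path $\pi$ is assigned a convergent branch $C_\pi$ whose itinerary is the label sequence of $\pi$, and $G(C_\pi)=C_{\sigma\pi}$.
\item The contact $\la C_\pi,C_{\pi'}\ra$ tends to $\infty$, uniformly, with the number of common initial edges.
\end{enumerate}
If $K$ is a single point, the graph consists of one vertex and one loop.
\end{prop}

\begin{proof}
Choose linear coordinates so that the common tangent of the branches in $\bigcup W_i$ is not $x=0$. The functions $\nu(J_{g_i})$ are continuous and finite on $K$. Fix an integer $N$ larger than all their values on $K$ and larger than every $m(\Gamma_i)t_i$.

{\em The graph.} The balls $B(\Gamma,N)$ are pairwise equal or disjoint, and they cover $K$ because its points have infinite skewness. So only finitely many of them meet $K$. These are the vertices. Each lies in a unique $W_i$, and we label it by $i$. Draw an edge $v\to v'$ if some $\nu\in K\cap v$ has $G\nu\in v'$. Then (1) and the last assertion are clear.

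For an edge $\epsilon:v\to v'$, with $v$ labelled by $i$, put $g_\epsilon=g_i$. By density, there is a convergent branch $\Gamma_\epsilon\in v$ with $g_i(\Gamma_\epsilon)\in v'$ whose valuation takes a value less than $N$ on $J_{g_i}$.

{\em The arcs.} For each vertex $v$, take a Puiseux root of some branch in $v$, and let $\varphi_v$ be its truncation below $x^N$. By \eqref{puiseux}, every branch in $v$ has a root congruent to $\varphi_v$ modulo $x^N$. Let $m$ be a common multiple of all $m(\Gamma_\epsilon)$ and of all denominators of exponents in the $\varphi_v$. Put
$$L=mN,\qquad \beta_v(t)=(t^m,\varphi_v(t^m)).$$
Each $\Gamma_\epsilon$ has a convergent parametrization $\gamma_\epsilon\equiv\beta_v\bmod t^L$, not necessarily primitive, and $\ord J_{g_\epsilon}(\gamma_\epsilon)<L$.

The first component of $g_\epsilon\circ\gamma_\epsilon$ has order $c_im$, so it equals $z^{c_im}$ for a local coordinate $z=z(t)$. The second component, read as a series in $z=x^{1/(c_im)}$, is a Puiseux root of $g_i(\Gamma_\epsilon)$. All other roots are obtained by multiplying $z$ by $(c_im)$-th roots of unity. Choose $z$ so that the root is congruent to $\varphi_{v'}$ modulo $x^N$, and put $\tau_\epsilon=z^{c_i}$. This is a power series in $t$ because $c_i$ is an integer. We get
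$$g_\epsilon\circ\gamma_\epsilon\equiv\beta_{v'}\circ\tau_\epsilon \bmod t^{c_iL}.$$
Thus Lemma \ref{lift} applies. Let $C_\pi$ be the branch parametrized by $\delta_\pi$.

{\em The itinerary.} Let $\pi$ start at a vertex $v$ with label $i$. The first component of $\delta_\pi$ is the $m$-th power of a coordinate $t+O(t^{L-m+1})$, and the second has order at least $m$. Hence $C_\pi$ has a root $\varphi\equiv\varphi_v\bmod x^N$.

Compute $\la\Gamma_i,C_\pi\ra$ from $\varphi$ by \eqref{puiseux}. If some term of the sum is at least $N$, the result is at least $N/m(\Gamma_i)>t_i$. Otherwise it equals the contact of $\Gamma_i$ with a branch in $v\subset W_i$, which also exceeds $t_i$. So $C_\pi\in W_i$, and (2) follows.

Finally, all $\delta_\pi$ have order $m$. If $\pi$ and $\pi'$ share $k\ge1$ initial edges, an equation of $C_{\pi'}$ vanishes on $\delta_\pi$ to order at least $L+k$. Therefore $\la C_\pi,C_{\pi'}\ra\ge(L+k)/m^2$, which proves (3).
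\end{proof}

\section{Proof of Theorems}

In \S\S\ref{goodballs}--\ref{integrality} we assume that $f$ is superattracting.

\subsection{Good balls}\label{goodballs}

\begin{definition}
A ball $B$ is {\em good} if the following hold.
\begin{itemize}
\item[(a)] If $\alpha(\nu)<\infty$, then $f_\bullet^n\nu\notin\overline B$ for all large $n$.
\item[(b)] If $f_\bullet^n\nu\in B$ and $\nu'\ge\nu$, then $c(f^n,\nu')=c(f^n,\nu)$, and hence $f_\bullet^n\nu'\ge f_\bullet^n\nu$.
\item[(c)] No $f_\bullet^n\nu_\mm$ lies in $B$.
\end{itemize}
A ball contained in a good ball is good.
\end{definition}

\begin{lem}\label{small}
If $D\notin S$, then $B(D,s)$ is good for all large $s$.
\end{lem}

\begin{proof}
Each $\la f_\bullet^n\nu_\mm,D\ra$ is finite, so by Lemma \ref{basic}(3) their supremum $r'$ is finite. Take $s>\max(r(D),ar')$. Then (c) is clear, and (a) follows from Lemma \ref{basic}(3).

If $\alpha(\nu)\le a$, then $\nu_\mm\le\nu\le a\nu_\mm$, so by Lemma \ref{basic}(1) the orbit of $\nu$ never enters $B(D,s)$. Consequently, $f_\bullet^n\nu\in B(D,s)$ implies $\alpha(f_\bullet^j\nu)>a$ for $0\le j\le n$. Applying Lemma \ref{basic}(2) at each step gives (b).
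\end{proof}

\begin{lem}\label{pull}
Let $B$ be good, and let $\Gamma$ be a branch with $f^n(\Gamma)\in B$. There is a ball $W=B(\Gamma,t_0)$ with the following properties.
\begin{enumerate}
\item The map $f_\bullet^n$ sends $W$ into $B$, and sends the base point of $W$ outside $B$.
\item The rate $c(f^n,\cdot)$ is constant on $W$.
\item Every branch in $B$ is the image under $f^n$ of a branch in $W$.
\end{enumerate}
For fixed $B$ and $\Gamma$, we have $t_0\to\infty$ as $n\to\infty$ through such $n$.
\end{lem}

We call $W$ the {\em pullback} of $B$ by $f^n$ at $\Gamma$.

\begin{proof}
Put $\Gamma'=f^n(\Gamma)$ and write $B=B(\Gamma',s)$. The function
$$\theta(t)=\la f_\bullet^n\nu_{\Gamma,t},\Gamma'\ra$$
is continuous on $[1,\infty]$. We have $\theta(1)\le s$ by (c), and $\theta(\infty)=\infty$. Let $t_0$ be the largest $t$ with $\theta(t)\le s$, so that $\theta(t_0)=s$. Every point of $W$ dominates some $\nu_{\Gamma,t}$ with $t>t_0$. Hence (1) and (2) follow from (b). The last assertion follows from (a).

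For (3), let $\psi$ be an equation of a branch $Q\in B$, so that $B=B(Q,s)$. Suppose that no branch of $\psi\circ f^n$ lies in $W$. By \eqref{contact}, the valuations $\nu_{\Gamma,t_0}$ and $\Gamma$ then agree on $\psi\circ f^n$. Their attraction rates agree too, by (2) and continuity. So
$$\la f_\bullet^n\nu_{\Gamma,t_0},Q\ra=\la\Gamma',Q\ra>s,$$
contrary to (1). Thus some branch of $\psi\circ f^n$ lies in $W$. It is mapped onto $Q$ because $f$ is finite.
\end{proof}

\subsection{Two returning branches}

\begin{prop}\label{loops}
Let $B$ be a good ball containing two distinct branches $\Gamma_0$ and $\Gamma_1$. Suppose that for each $i$ there are infinitely many $n$ with $f^n(\Gamma_i)\in B$ and $c(f^n,\Gamma_i)\in\Z$. Then $B$ contains a Cantor bouquet.
\end{prop}

\begin{proof}
Choose such a time $n_i\ge2$ for each $i$, put $g_i=f^{n_i}$, and let $W_i$ be the pullback of $B$ by $g_i$ at $\Gamma_i$. If the $n_i$ are large, then $\overline W_0$ and $\overline W_1$ are disjoint subsets of $B$. Define $G$ and itineraries on $\overline W_0\cup\overline W_1$ as in \S4.2. By Lemma \ref{pull}(3), every finite word is the beginning of the itinerary of some branch. By compactness, every infinite sequence is the itinerary of some valuation.

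Let $\Omega_\ell\subset\{0,1\}^\N$ consist of the sequences in which every run of equal symbols has length at most $2\ell$, and every run but the first has length $\ell$ or $2\ell$. This set is closed, uncountable and invariant under $\sigma$. For $\ell=1,3,9,\dots$ these sets are pairwise disjoint. The function $J_{g_0}J_{g_1}$ has finitely many branches, each with at most one itinerary, so some $\Omega_\ell$ contains none of their itineraries.

Let $K$ be the set of valuations with itinerary in this $\Omega_\ell$. It is compact and $G(K)\subset K$. By (a), its points have infinite skewness. In particular they are not base points, and $K\subset W_0\cup W_1$. So Proposition \ref{shadow} applies.

Take a sequence in $\Omega_\ell$ which is not eventually periodic, and a path having it as label sequence. Some vertex occurs infinitely often, which cuts a tail of the path into loops at that vertex. If the label words of these loops commuted pairwise, they would all be powers of one word, and the sequence would be eventually periodic. So two of the loops, $\lambda$ and $\lambda'$, have non-commuting words.

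The loops $\pi_0=\lambda\lambda'$ and $\pi_1=\lambda'\lambda$ have different words of equal length, and both represent the same iterate $f^q$. For $\omega\in\{0,1\}^\N$, let $C_\omega$ be the branch assigned to the path $\pi_{\omega_0}\pi_{\omega_1}\cdots$. These branches are distinct because their itineraries are. By Proposition \ref{shadow}(2) and (3), they form a Cantor bouquet.
\end{proof}

\subsection{Integrality of attraction rates}\label{integrality}
The attraction rate at a branch is in general only rational. The next lemma lets us find integral ones.

\begin{lem}\label{primes}
Let $B(D,s)$ be good, and let $C$ be a branch with $f^n(C)\in B(D,s)$. Then the integer $N_n:=m(C)\,c(f^n,C)$ has no prime factor larger than $\max(e,m(C),m(D))$.
\end{lem}

\begin{proof}
We use the proof of Lemma \ref{pull} with $\Gamma=C$. Take an irrational $t$ slightly larger than $t_0$, and put
$$\nu=\nu_{C,t},\qquad \nu'=f_\bullet^n\nu,\qquad c=c(f^n,\nu)=c(f^n,C)\in\Q.$$
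By (b) we have $\nu'\le f^n(C)$, so $\alpha(\nu')=\theta(t)$ is close to $s$. Since $\la f^n(C),D\ra>s$, we may assume that $\nu'<D$.

A valuation of finite skewness extends to the fraction field of $R$; write $\Lambda(\cdot)$ for its value group. The ring $R$ is free of rank $e$ over $f^*R$, and the ramification index of a finite field extension is at most its degree. Applying this to each of the $n$ steps, we see that
$$I:=[\Lambda(\nu):\Lambda(f_*^n\nu)]=[\Lambda(\nu):c\,\Lambda(\nu')]$$
is a product of positive integers not exceeding $e$.

By \eqref{contact}, the value of $\nu$ on an irreducible series either lies in $\frac1{m(C)}\Z$ or is an integer multiple of $t$. Also, $\Lambda(\nu)$ contains $1$ and $m(C)t$. Therefore $\Lambda(\nu)$ has rank two, and $\Lambda(\nu)\cap\Q=\frac1u\Z$ for some $u$ dividing $m(C)$. The group $\Lambda(\nu')$ has rank two as well, so $\alpha(\nu')$ is irrational. The same argument gives $\Lambda(\nu')\cap\Q=\frac1{u'}\Z$ for some $u'$ dividing $m(D)$.

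Since $c$ is rational, the quotient $\frac1u\Z\big/\frac c{u'}\Z$ embeds in $\Lambda(\nu)/c\Lambda(\nu')$. Hence $cu/u'$ is an integer dividing $I$. The lemma now follows from
$$N_n=\frac{cu}{u'}\cdot u'\cdot\frac{m(C)}u. \qedhere$$
\end{proof}

\begin{prop}\label{key}
Let $(C,D)$ be admissible, with $D\notin S$. If $\la f^n(C),D\ra$ is unbounded, then every ball centered at $D$ contains a Cantor bouquet.
\end{prop}

\begin{proof}
By Lemma \ref{small} it is enough to treat a good ball $B$. The branches $C_n=f^n(C)$ are pairwise distinct, since a finite orbit avoiding $D$ has bounded contact with $D$. Infinitely many of them lie in $B$.

By Lemma \ref{primes}, the corresponding integers $N_n$ involve only finitely many primes. Pass to a subsequence $n_0<n_1<\cdots$ along which the exponent of each prime is nondecreasing. Then
$$c(f^{n_j-n_i},C_{n_i})=N_{n_j}/N_{n_i}\in\Z\qquad(i<j).$$
Proposition \ref{loops} applies to $C_{n_0}$ and $C_{n_1}$.
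\end{proof}

\subsection{Proof of Theorem \ref{main1}}\label{proof1}
In view of Lemma \ref{fast}, it suffices to prove the following claim.

\smallskip
{\em If $D$ is wild, then $f$ is superattracting and every ball centered at $D$ contains a Cantor bouquet.}
\smallskip

Let $(C,D)$ be an admissible pair of convergent branches with no exponential bound. By Arnold's theorem, $f$ is not invertible.

Suppose that $f$ has exactly one nonzero eigenvalue, and use the coordinates of Lemma \ref{rankone}. The branch $\{x=0\}$ is fixed, so it is not $C$. The contact of $f^n(C)$ with $Y=\{y=0\}$ therefore tends to $\infty$. If $D\ne Y$, then $\la f^n(C),D\ra=\la Y,D\ra$ for large $n$. If $D=Y$, then Lemma \ref{local} gives an exponential bound. Both cases are excluded, so $f$ is superattracting.

Suppose next that $D\in S$, and apply Lemma \ref{local} to $g=f^2$. We have $\kappa\ge1$, for the following reason. If $S$ is a segment, it contains the fixed points $\nu_{D,t}$ for all large $t$, so $\kappa=1$. If $S=\{D\}$, the finite numbers $\la g_\bullet^n\nu_\mm,D\ra$ tend to $\infty$, which rules out $\kappa<1$.

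The ball in Lemma \ref{local} is therefore mapped into itself by $g_\bullet$. Each of the $g$-orbits of $C$ and $f(C)$ either avoids this ball or eventually stays in it. In both cases its contact with $D$ grows at most exponentially, a contradiction.

Hence $D\notin S$, and Proposition \ref{key} proves the claim. \qed

\subsection{Proof of Theorem \ref{main2}}
Let $D$ be wild, and let $z_0=0,z_1,z_2,\dots$ be its infinitely near points. By Noether's formula, a branch which does not pass through $z_j$ has contact at most $j$ with $D$. A bouquet contains two distinct periodic branches, $C_{000\cdots}$ and $C_{111\cdots}$. So, by the claim in \S\ref{proof1}, each $z_j$ lies on two distinct branches fixed by some $f^q$, and we may take $q\ge2$.

Assume that uncountably many infinitely near points lie on wild branches, and consider the lowest level at which there are uncountably many. We find a composition of point blow-ups $X\to(\C^2,0)$, an exceptional curve $E\subset X$, and a single iterate $g=f^q$ with $q\ge2$, such that infinitely many points $z\in E$ lie on the strict transforms of two distinct $g$-invariant branches.

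The lift $\tilde g:X\dashrightarrow X$ is holomorphic outside a finite set. Discard the points $z$ in this set, and those on other exceptional curves. Then $\tilde g$ fixes each remaining $z$, so it restricts to the identity on $E$.

Let $\xi$ be a local equation of $E$ at $z$. The ideal $\mm$ pulls back to $(\xi^b)$ for some $b\ge1$. Since $g^*\mm\subset\mm^2$, the function $\xi\circ\tilde g$ is divisible by $\xi^2$. Hence $\tilde g$ has eigenvalues $1$ and $0$ at $z$. By Lemma \ref{rankone}, at most two branches at $z$ are mapped onto themselves. But we have three, namely $E$ and the two strict transforms. This contradiction proves the theorem. \qed

\subsection{Proof of Theorem \ref{main3}}

\subsubsection{\bf Preparation}
A valuation $\nu$ takes the value $1$ on all linear forms, except possibly the multiples of one of them. The components of $F$ are coprime, so one of them has value $c$. Thus $c(f,\nu)=c$ for every $\nu$. Moreover $f_\bullet\nu_\mm=\nu_\mm$, and $f$ acts on tangents of branches by $T$.

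Let $g=f^q$ and $d=c^q$. Let $p$ be the direction of $Y=\{y=0\}$, and let $k$ be the exponent of $y$ in the initial form of $y\circ g$. Then $k$ is the local degree of $T^q$ at $p$ if $T^q(p)=p$, and $k=0$ otherwise. Reading off initial forms, we get
\begin{equation}\label{root}
\nu(y)=1+\rho,\ \ \rho>0,\ \ k\rho<1\quad\Longrightarrow\quad g_\bullet\nu(y)=1+k\rho/d.
\end{equation}

The fixed point $\nu_\mm$ lies in $S$. If $S$ were a segment, it would contain $\nu_{Y,1+\rho}$ for some line $Y$ and all small $\rho>0$. Then \eqref{root} with $q=2$ would give $k=d$, so $T$ would have an exceptional point. Hence $S=\{\nu_\mm\}$. By Lemma \ref{basic}(3), {\em every ball $B(\Gamma,s)$ with $s>1$ is good}.

From now on let $T^q(p)=p$. We have $k<d$, because a cycle of totally ramified points has length at most two and is exceptional. The total multiplicity of the factors of a series that are tangent to $p$ is the exponent of $y$ in its initial form. This gives two counts.
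\begin{itemize}
\item[(M1)] The factors of $J_g$ tangent to $p$ have total multiplicity $k-1$.
\item[(M2)] If $\phi$ is an irreducible equation of a branch $P$ tangent to $p$, the factors of $\phi\circ g$ tangent to $p$ have total multiplicity $k\,m(P)$.
\end{itemize}

\subsubsection{\bf Sufficiency}
Assume $(*)$, and suppose that $f$ has a Cantor bouquet. The branch $P=C_{000\cdots}$ is periodic, and so is its tangent $p$. For large $j$, the branch $Q=C_{0^j1000\cdots}\ne P$ is tangent to $p$. Some iterate of $f$ fixes $P$ and sends $Q$ to $P$. If the cycle of $p$ is not critical, this contradicts (M2) with $k=1$.

So the cycle is critical. Let $q$ be its period, and choose coordinates in which the branch given by $(*)$ is $Y=\{y=0\}$. Write $y\circ g=y^{k'}\psi$ with $y\nmid\psi$. Since $g|_Y$ is not constant, $J_g$ vanishes along $Y$ to order exactly $k'-1$. By $(*)$ and (M1), we get $k'=k$. By (M2), $\psi$ has no branch tangent to $p$. It follows that
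$$\la g(\Gamma),Y\ra-1=\frac kd\,\bigl(\la\Gamma,Y\ra-1\bigr)$$
for every branch $\Gamma\ne Y$ tangent to $p$. As $0<k<d$, such a branch has an infinite orbit. This contradicts the finiteness of the orbits of $P$ and $Q$. Hence there is no bouquet, and Theorem \ref{main1} gives the Arnold property.

\subsubsection{\bf Necessity}
Assume that $f$ has no bouquet. Let $p$ lie on a critical cycle of period $q$, so that $2\le k<d$.

We first find a $g$-invariant branch tangent to $p$. Put $U_0=B(Y,1+\rho)$ with $0<\rho<1/k$. By (M2), some branch $\Gamma_1$ tangent to $p$ is mapped onto $Y$. Let $U_1$ be the pullback of $U_0$ by $g$ at $\Gamma_1$. By \eqref{root}, $U_1\subset U_0$.

Inductively, use Lemma \ref{pull}(3) to choose a branch $\Gamma_{n+1}\in U_n$ mapped onto $\Gamma_n$, and let $U_{n+1}$ be the pullback of $U_n$ by $g$ at $\Gamma_{n+1}$. By Lemma \ref{pull}(1), $U_{n+1}$ does not contain the base point of $U_n$. Hence $U_{n+1}\subset U_n$.

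Let $\nu$ be the supremum of the base points of the $U_n$. It is the least element of $\bigcap\overline U_n$, and this intersection is mapped into itself by $g_\bullet$. Property (a) for $U_0$ gives $\alpha(\nu)=\infty$. So $\nu$ is maximal, the intersection is $\{\nu\}$, and $g_\bullet\nu=\nu$. If $\nu$ is a branch, call it $P$. Otherwise apply Proposition \ref{shadow} to the ball $U_0$, the map $g$ and $K=\{\nu\}$. In either case we obtain a $g$-invariant branch $P=\{\phi=0\}$ tangent to $p$.

Suppose that another branch $Q$ tangent to $p$ is mapped onto $P$ by $g$. Then $Q\in B(P,s)$ for some $s>1$. All attraction rates are integers, so Proposition \ref{loops} applied to $P$ and $Q$ produces a bouquet. Hence no such $Q$ exists, and (M2) shows that $\phi^k$ divides $\phi\circ g$.

It follows that $\phi^{k-1}$ divides $d(\phi\circ g)=(d\phi\circ g)\,Dg$. Multiplying by the adjugate of $Dg$, we see that it divides $J_g\cdot(d\phi\circ g)$. Since $g(P)=P$ and $d\phi$ does not vanish identically on $P$, it divides $J_g$. Now (M1) forces $m(P)=1$ and leaves no room for another branch of $J_g$ tangent to $p$. This is $(*)$.

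The last assertion of the theorem follows, since an exceptional point lies on a critical cycle. \qed

\section{Perspectives}\label{persp}

\subsection{Further problems}

\subsubsection{\bf Degenerate leading parts}
Theorem \ref{main1} covers all finite germs, but its criterion is dynamical. We have converted it into a condition on the critical curve only under the hypotheses of Theorem \ref{main3}. In general the attraction rates are not integers, and an explicit test would have to take account of the divisibility condition in Proposition \ref{loops}.

\subsubsection{\bf Higher dimensions}
Gignac's bound for very general members of linear systems holds in every dimension \cite{G}. We do not know whether Theorem \ref{main2}, in which one of the two subvarieties is arbitrary, has an analogue there. The proof of Lemma \ref{lift} works in any dimension, whereas \S5 depends on the tree structure and on Theorem \ref{GR}.

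\subsection{Concluding remark}
For a plane germ there is no intermediate regime. If one admissible pair of convergent branches violates the exponential bound, then no sequence bounds the growth for all pairs, and the cause is the mechanism of Gignac's example.

\end{document}
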